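# The L¹ ergodic theorem for semisimple groups and lattices, and property (T)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ball averages on a semisimple Lie group, or on any of its lattices, satisfy the pointwise ergodic theorem for all integrable functions in all ergodic actions if and only if the group has Kazhdan's property (T). The same holds for the weak (1,1) maximal inequality. Without property (T), both statements still hold in every action with a spectral gap.

## 1. Introduction

Let $G$ be a connected semisimple Lie group with finite centre and no compact factors, and let $\Gamma$ be any lattice in $G$. Fix a maximal compact subgroup $K$ and put $|g|=d(gK,K)$, using the Killing metric. We consider two kinds of families $G_t$:

* *Riemannian balls* $B_t=\{g:|g|\le t\}$;
* *norm balls* $\{g:\|\tau(g)\|\le e^t\}$, where $\tau$ is a finite-dimensional representation with finite kernel and $\|\cdot\|$ is any norm on matrices.

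An *action* is a measure-preserving Borel action on a standard probability space $(X,\mu)$. We write $xg=g^{-1}x$, and $\nu f(x)=\int f(xg)\,d\nu(g)$ for a measure $\nu$ on the acting group. Fix an integer $t_0\ge1$ with $B_1\subset G_{t_0}$. For $t\ge t_0$ put
$$\beta_tf(x)=\frac1{\operatorname{vol}G_t}\int_{G_t}f(xg)\,dg,\qquad \lambda_tf(x)=\frac1{|\Gamma\cap G_t|}\sum_{\gamma\in\Gamma\cap G_t}f(x\gamma).$$

### Previous results

For Riemannian balls, the pointwise ergodic theorem for $\beta_t$ in $L^p$, $p>1$, is due to Nevo [N], Nevo–Stein [NS] and Margulis–Nevo–Stein [MNS]. Gorodnik and Nevo [GN] extended it to lattices and to more general families, again for $p>1$. Bowen and Nevo [BN] reached $L\log L$ for groups of real rank one. Strömberg [St] proved the weak (1,1) inequality on $G/K$ itself, but the transference principle is unavailable because $G$ is not amenable.

For general actions, the known results in $L^1$ are negative. Tao [T] disproved the $L^1$ theorem for word balls in free groups, and Bowen and Burton [BB] disproved it for $\mathrm{PSL}_2(\mathbb R)$. The introduction of [BB] records the problem of whether ball averages can be pointwise ergodic in $L^1$ for any non-amenable group. To my knowledge no example was known.

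### New results

**Theorem A.** *Let $G_t$ be the Riemannian balls or, if $G$ is simple, any family of norm balls. The following are equivalent.*

1. *$G$ has property (T).*
2. *In every ergodic action of $G$, $\beta_tf\to\int f\,d\mu$ almost everywhere for every $f\in L^1$.*
3. *In every ergodic action of $\Gamma$, $\lambda_tf\to\int f\,d\mu$ almost everywhere for every $f\in L^1$.*
4. *In every ergodic action of $G$, the operator $f\mapsto\sup_t\beta_t|f|$ has weak type (1,1).*
5. *In every ergodic action of $\Gamma$, the operator $f\mapsto\sup_t\lambda_t|f|$ has weak type (1,1).*

For example, Birkhoff's theorem holds in full for norm balls in $\mathrm{SL}_n(\mathbb Z)$ when $n\ge3$, and fails when $n=2$.

Theorem A follows from two more precise statements. An action has a *spectral gap* if the space $L^2_0(X)$ of mean-zero functions has no almost invariant vectors. A $G$-action has a *strong spectral gap* if this holds for every simple factor. Following [GN], $G_t$ is *well balanced* if, for some $\varepsilon>0$,
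$$\beta_t\{g:|g^{(i)}|\le\varepsilon t\}=O(e^{-\varepsilon t})$$
for the component $g^{(i)}$ in each simple factor. Riemannian balls are well balanced [GN, Thm. 3.17]. Our hypothesis is:

**(SG)** The action has a strong spectral gap, or it has a spectral gap and $G_t$ is well balanced.

For a $\Gamma$-action, (SG) refers to the induced $G$-action. Induction preserves spectral gaps [GN, Rem. 4.9(2)]. So for the families in Theorem A, (SG) holds whenever the action has a spectral gap. Under property (T), this covers every ergodic action.

**Theorem B.** *Let $G_t$ be Riemannian balls or norm balls. Consider an action of $G$ or $\Gamma$ satisfying (SG), and let $\mathcal A_t$ be $\beta_t$ or $\lambda_t$ respectively. There is $C$ such that for all $f\in L^1$ and $\alpha>0$,*
$$\min\Big\{1,\ \sum_{n\ge t_0}\mu\Big(\sup_{n\le t\le n+1}\mathcal A_t|f|>\alpha\Big)\Big\}\le\frac{C\|f\|_1}{\alpha}.\tag{1}$$
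*Moreover, for every $\varepsilon>0$,*
$$\sum_{n\ge t_0}\mu\Big(\sup_{n\le t\le n+1}\Big|\mathcal A_tf-\int f\,d\mu\Big|>\varepsilon\Big)<\infty.\tag{2}$$
*In particular, the weak (1,1) maximal inequality and the pointwise ergodic theorem in $L^1$ hold.*

**Theorem C.** *Suppose $G$ does not have property (T), and let $G_t$ be as in Theorem A. There are an action of $G$, ergodic under $\Gamma$, and nonnegative $f,\tilde f\in L^1$ such that*
$$\limsup_{t\to\infty}\beta_tf=\limsup_{t\to\infty}\lambda_t\tilde f=\infty\quad\text{almost everywhere.}$$

The assertion about $\beta_t$ in Theorem C is the theorem of [BB] when $G=\mathrm{PSL}_2(\mathbb R)$.

### The mechanism

Theorem B is modelled on the following observation.

**Proposition 1.** *Let $P$ be a Markov operator preserving $\mu$, with $R=\sum_{n\ge1}\|P^n\|_{L^2_0}<\infty$. Then*
$$\min\Big\{1,\sum_{n\ge1}\mu(P^n|f|>\alpha)\Big\}\le(2+2R)\|f\|_1/\alpha,$$
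*and $P^nf\to\int f\,d\mu$ almost everywhere for every $f\in L^1$.*

*Proof.* Take $f\ge0$, and let $(\xi_j)_{j\in\mathbb Z}$ be the stationary chain. Put
$$E_n=\{P^nf>\alpha\},\qquad Z=\sum_{n\le N}1_{E_n}(\xi_{-n}),\qquad s=\mathbb EZ.$$
The sequence $P^nf(\xi_{-n})=\mathbb E[f(\xi_0)\mid\xi_j,\ j\le-n]$ is a reverse martingale. Hence $\mathbb P(Z>0)\le\|f\|_1/\alpha$ by Doob's inequality.

On the other hand, $\mathbb EZ^2\le s^2+(1+2R)s$. Cauchy–Schwarz gives $\mathbb P(Z>0)\ge s/(s+1+2R)$, which proves the inequality. Convergence is clear on the dense subspace $L^2$, and so extends to $L^1$. ∎

The martingale is that of Oseledets and Rota, and the second-moment step is that of Chung and Erdős. Under this hypothesis convergence was known for $p>1$; see [CL, §3]. Without a gap the $L^1$ statement fails even for self-adjoint $P$ [O].

Ball averages are not powers of a Markov operator, and weak type inequalities cannot be averaged. We therefore decompose the balls into monotone sequences of spheres (§3). We then replace Doob's inequality by a maximum principle, which can be averaged (§§4–5). Theorem C is proved in §6.

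## 2. Preliminaries

The letters $c,C$ denote positive constants that may change from line to line.

Let $\mathfrak a^+\subset\mathfrak a$ be a closed Weyl chamber, and let $\rho$ be the half-sum of the positive roots with multiplicities. Put $l=\dim\mathfrak a$ and $a_H=\exp H$. With $m_K$ the Haar probability measure on $K$, define
$$\sigma_H=m_K*\delta_{a_H}*m_K.$$
Bi-$K$-invariant measures commute under convolution. Haar measure equals $\int_{\mathfrak a^+}\sigma_HJ(H)\,dH$. Here $J(H)\le Ce^{2\rho(H)}$ everywhere, and $J(H)\ge ce^{2\rho(H)}$ at distance at least $1$ from the walls.

Our families are admissible in the sense of [GN, Thm. 3.14]. We use two results of that paper.

**(F1)** $|\Gamma\cap G_t|\asymp\operatorname{vol}G_t$ [GN, Thm. 4.2 and Lemma 6.5].

**(F2)** Under (SG) there is $\eta>0$ such that $\sup_te^{\eta t}|\mathcal A_tf-\int f|$ is integrable for every bounded $f$ [GN, Thms. 4.3 and 4.8].

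We also use the theorems of Cowling and Cowling–Haagerup–Howe, in the following form [GN, Thms. 5.4 and 5.6].

**(F3)** In a unitary representation of a simple group without almost invariant vectors, $\|\sigma_H\|\le Ce^{-\eta|H|}$ for some $\eta>0$.

Write $H=\sum_iH^{(i)}$ according to the simple factors, and set
$$\Theta_\varepsilon=\{H\in\mathfrak a^+:|H^{(i)}|\ge\varepsilon|H|\text{ for all }i\}.$$

**Lemma 2.** *Let $\Theta=\mathfrak a^+$ if the $G$-action has a strong spectral gap. If it only has a spectral gap, let $\Theta=\Theta_\varepsilon$ for any $\varepsilon>0$. Then for some $\eta>0$,*
$$\|\sigma_H\|_{L^2_0}\le Ce^{-\eta|H|}\qquad(H\in\Theta).\tag{3}$$

*Proof.* The operator $\sigma_H$ is the product of the corresponding operators for the simple factors. So the first case is (F3).

In the second case, let $\nu_i$ be the uniform measure on the unit ball of the $i$-th factor. These are commuting self-adjoint contractions, and $\|\prod_i\nu_i\|_{L^2_0}<1$. By the joint spectral theorem, the $K$-fixed part of $L^2_0$ is an orthogonal sum of subspaces $\mathcal H_i$, invariant under every $\sigma_H$, with $\|\nu_i|_{\mathcal H_i}\|<1$.

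Consider the representation of the $i$-th factor generated by $\mathcal H_i$. Its space of spherical vectors is exactly $\mathcal H_i$. Hence $\nu_i$ has norm less than $1$ on it, and (F3) applies. This gives $\|\sigma_H\|_{L^2_0}\le C\exp(-\eta\min_i|H^{(i)}|)$. ∎

## 3. Decomposing balls into tracks

Since we argue by duality, we work with the inverse sets $G_t^{-1}$. Put $p(H)=|H|$ for Riemannian balls. For norm balls put $p(H)=\max_\chi(-\chi(H))$, where $\chi$ runs over the weights of $\tau$. The weights span $\mathfrak a^*$ and sum to zero, so in both cases $p$ is sublinear and positive away from $0$. Define
$$Q=\{H\in\mathfrak a^+:p(H)\le1\},\qquad D_t=K\exp(tQ)K,\qquad\delta=\max_Q2\rho.$$
By equivalence of norms, there is an integer $n_0$ such that, for large $t$,
$$D_{t-n_0}\subset G_t^{-1},\qquad G_t^{-1}B_1\subset D_{t+n_0}.\tag{4}$$
Increasing $n_0$, we may assume the second inclusion for all $t\ge t_0$. Let $b_n$ be the uniform probability measure on $D_n$.

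Given a cone $\Theta\subset\mathfrak a^+$ and $c_0>0$, a *track* is a family $(H_n)_{n\in I}$ in $\mathfrak a^+$, with $I\subset\mathbb N$, such that
$$H_m-H_n\in\Theta,\qquad|H_m-H_n|\ge c_0(m-n)\qquad(m\ge n\text{ in }I).$$

**Lemma 3.** *We have $\operatorname{vol}D_t\asymp t^de^{\delta t}$ for $t\ge1$ and some $d\ge0$. For Riemannian balls, $d=(l-1)/2$ and $\delta=2|\rho|$.*

*Under (SG), there are a cone $\Theta$ satisfying (3), a constant $c_0>0$, and a measurable family of tracks $(H_n(\omega))_{n\in I(\omega)}$, indexed by a finite measure space $\Omega$, such that*
$$b_n\le\int_\Omega1_{I(\omega)}(n)\,\sigma_{H_n(\omega)}\,d\omega+r_n.\tag{5}$$
*Here the $r_n$ are positive measures with $\sum_n\|r_n\|<\infty$.*

*Proof.* In each case we show that $\operatorname{vol}D_n\ge cn^de^{\delta n}$. We also construct a finite measure space $\Omega$ and maps $H_n:\Omega\to\mathfrak a$ with
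$$(H_n)_*d\omega\ \ge\ c\,n^{-d}e^{2\rho(H)-\delta n}1_{nQ}(H)\,dH.\tag{6}$$
This implies the upper volume bound. After rescaling $d\omega$, it also implies $b_n\le\int1_{\mathfrak a^+}(H_n)\sigma_{H_n}\,d\omega$.

*Riemannian balls.* Let $v=\rho/|\rho|$, an interior point of $\mathfrak a^+$. Take
$$\Omega=\{(s,w):s\ge0,\ w\in v^\perp,\ |w|^2\le2s\},\qquad d\omega=e^{-\delta s}\,ds\,dw,$$
$$H_n(s,w)=(n-s)v+\sqrt n\,w.$$
Every $H\in nQ$ has this form, because $|H|\le n$ gives $n|w|^2\le n^2-(n-s)^2\le2ns$. The Jacobian is $n^d$, and $2\rho(H_n)=\delta(n-s)$. This proves (6). For large $n$, the points with $1\le s\le2$ and $|w|\le1$ lie in $nQ$ and far from the walls. This proves the lower volume bound.

Choose $\Theta$ as in Lemma 2, with $v$ in its interior. For $m>n\ge C_0s$,
$$H_m-H_n=(m-n)\Big(v+\frac w{\sqrt m+\sqrt n}\Big),\qquad\frac{|w|}{\sqrt m+\sqrt n}\le(2C_0)^{-1/2}.$$
So for large $C_0$ we obtain tracks by setting $I(\omega)=\{n\ge C_0s:H_n\in\mathfrak a^+\}$. The discarded terms have total mass at most a constant times $\int s\,d\omega<\infty$. They form the $r_n$.

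*Norm balls.* Now $Q$ is a polytope. Let $Q_0$ be the face on which $2\rho=\delta$, let $d=\dim Q_0$, and let $dv$ be normalized Lebesgue measure on $Q_0$.

Fix a ball $Y\subset\mathfrak a^+$ at distance at least $1$ from the walls, and put $c_1=\max_Yp$. Then $(n-c_1)Q_0+Y\subset nQ$ for $n\ge c_1$. This gives the lower volume bound.

For $H\in nQ$, write $H/n$ as a convex combination of the vertices of $Q$. Since $2\rho<\delta$ at each vertex outside $Q_0$,
$$\operatorname{dist}(H,nQ_0)\le C_0(\delta n-2\rho(H)).$$
Take
$$\Omega=\{(v,z)\in Q_0\times\mathfrak a:|z|\le1-2C_0\rho(z)\},\qquad d\omega=e^{2\rho(z)}\,dv\,dz,\qquad H_n=nv+z.$$
The measure is finite because $2\rho(z)\le(1-|z|)/C_0$ on $\Omega$. For $H\in nQ$, the pair $(v,H-nv)$ lies in $\Omega$ whenever $v$ is within $1/n$ of the point of $Q_0$ nearest to $H/n$. These $v$ have measure at least $cn^{-d}$, which proves (6).

Put $I(\omega)=\{n:H_n\in\mathfrak a^+\}$ and $r_n=0$. The increments are $(m-n)v$, and $0\notin Q_0$. It remains to arrange $Q_0\subset\Theta$. This is automatic if $\Theta=\mathfrak a^+$.

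Suppose instead that $G_t$ is well balanced. If some $v\in Q_0$ had $v^{(i)}=0$, then $K\exp((n-c_1)v+Y)K$ would have bounded $i$-th component and occupy a fraction at least $cn^{-d}$ of $D_n$. This contradicts well-balancedness. By compactness, $Q_0\subset\Theta_\varepsilon$ for some $\varepsilon>0$. ∎

## 4. A maximum principle

Fix $\Lambda$ so large that $e^{-\Lambda|g|}$ is integrable on $G$. Let $\kappa$ be the probability measure with density proportional to this function. It is symmetric and bi-$K$-invariant.

Call a Borel function $\phi:X\to[0,\infty]$ *tame* if
$$\phi(xg)\le e^{\Lambda|g|}\phi(x)\qquad\text{for all }x,g.$$
Tame functions are $K$-invariant, and sums of tame functions are tame. By the triangle inequality, $\kappa F$ is tame for every Borel $F\ge0$.

**Lemma 4.** *Let $(H_n)_{n\in I}$ be a finite track. Let $\phi_n,W_n$ be tame functions satisfying*
$$\sum_{m\in I,\ m\ge n}\sigma_{H_m-H_n}\phi_m\le W_n\qquad(n\in I).$$
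*Then for every $L>0$,*
$$\sum_{n\in I}\sigma_{H_n}\big(\phi_n1_{\{W_n\le L\}}\big)\le CL\quad\text{everywhere,}$$
*where $C$ depends only on $G$ and $\Lambda$.*

*Proof.* As in [St] and [BN], we compare spheres with pieces of horospheres.

Let $G=KAN$ be the Iwasawa decomposition, and let $\bar N$ be opposite to $N$. Let $U\subset\bar N$ be the exponential of the closed unit ball for an inner product making the root spaces orthogonal. Then $U=U^{-1}$, and $a_HUa_H^{-1}\subset U$ for $H\in\mathfrak a^+$. We write $|E|$ for the Haar measure of $E\subset\bar N$.

For $u\in U^2$ write $u=k(u)a(u)n(u)$. Then
$$ua_H=k(u)a_H\cdot a(u)\,\big(a_H^{-1}n(u)a_H\big).$$
The last two factors stay in a fixed compact set for $H\in\mathfrak a^+$. So every tame $\phi$ satisfies
$$C_1^{-1}\phi(yua_H)\le\phi(yk(u)a_H)\le C_1\phi(yua_H).\tag{7}$$
Harish-Chandra's formula
$$\int_K\Psi\,dk=c\int_{\bar N}\Psi(k(u))e^{-2\rho(\log a(u))}\,du$$
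holds for right $Z_K(\mathfrak a)$-invariant $\Psi\ge0$. Together with (7) it gives
$$\int_{U^2}\phi(yua_H)\,du\le C\sigma_H\phi(y).\tag{8}$$

Write $a_n=a_{H_n}$ and $g_n=\phi_n1_{\{W_n\le L\}}$. By invariance of $dk$,
$$\sigma_{H_n}g_n(x)=\frac1{|U|}\int_K\int_Ug_n(xk\,k(u)a_n)\,du\,dk.$$
By (7), it therefore suffices to prove, for each $y\in X$, that
$$\sum_m\int_{O_m}\phi_m(yua_m)\,du\le CL,\qquad\text{where }O_m=\{u\in U:W_m(yua_m)\le C_1L\}.\tag{9}$$

The sets $U_n=a_nUa_n^{-1}\subset U$ are symmetric and decrease with $n$. In increasing order of $n$, choose maximal sets $S_n\subset O_n$ such that all the sets $vU_j$, with $j\le n$ and $v\in S_j$, are pairwise disjoint. These sets lie in $U^2$. So each $S_n$ is finite, and
$$\sum_n\sum_{v\in S_n}|U_n|\le|U^2|.$$
By maximality, each $u\in O_m$ lies in $vU_nU_m^{-1}\subset vU_n^2$ for some $n\le m$ and $v\in S_n$. Hence the left side of (9) is at most
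$$\sum_n\sum_{v\in S_n}\sum_{m\ge n}\int_{U_n^2}\phi_m(yvwa_m)\,dw
=\sum_n\sum_{v\in S_n}\frac{|U_n|}{|U|}\sum_{m\ge n}\int_{U^2}\phi_m(yva_n\,w\,a_{H_m-H_n})\,dw.$$
By (8) and the hypothesis, the sum over $m$ on the right is at most $CW_n(yva_n)\le CC_1L$. This proves (9). ∎

## 5. Proof of Theorem B

By Lemma 3, (4) and (F1), we have $\mathcal A_t\le C\mathcal A_{n+1}$ for $n\le t\le n+1$. So it suffices to prove (1) for integer radii and Borel $f\ge0$.

### The inequality for G

Put $E_n=\{\beta_{n-n_0}f>\alpha\}$. By (4), $u^{-1}G_{n-n_0}\subset D_n^{-1}$ for every $u\in B_1$, and these two sets have comparable volumes. Hence the adjoint $b_n^*$ satisfies
$$b_n^*f(xu)\ge c\alpha\qquad(x\in E_n,\ u\in B_1).\tag{10}$$

Restrict all indices to a finite set for which $s=\sum_n\mu(E_n)\le2$. We show that $\alpha s\le C\|f\|_1$. This implies (1): if the full sum exceeds $1$, use the first partial sum that does so.

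Take $\Theta$ and $c_0$ from Lemma 3, and let $Z$ be a maximal $1$-separated subset of $\Theta$. Define tame functions $\phi_n=\kappa1_{E_n}$ and
$$W_n=e^\Lambda\Big(s+\sum_{m\ge n}\ \sum_{\substack{H\in Z\\|H|\ge c_0(m-n)-1}}\kappa\big|\sigma_H(1_{E_m}-\mu(E_m))\big|\Big).$$

These functions satisfy the hypothesis of Lemma 4 for every track simultaneously. Indeed, choose $H\in Z$ within distance $1$ of $H_m-H_n$. Tameness and the identity $\sigma_H\kappa=\kappa\sigma_H$ give
$$\sigma_{H_m-H_n}\phi_m\le e^\Lambda\kappa\sigma_H1_{E_m}\le e^\Lambda\Big(\mu(E_m)+\kappa\big|\sigma_H(1_{E_m}-\mu(E_m))\big|\Big).$$

The set $Z$ has polynomial growth. So (3) and Cauchy–Schwarz give, for some $\eta'>0$,
$$\sum_n\int_{E_n}W_n\,d\mu\le e^\Lambda s^2+C\sum_n\sum_{m\ge n}e^{-\eta'(m-n)}\sqrt{\mu(E_n)\mu(E_m)}\le C_2s.$$
By Markov's inequality, the sets $E_n'=E_n\cap\{W_n\le2C_2\}$ satisfy $\sum_n\mu(E'_n)\ge s/2$.

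Put $L=2C_2e^\Lambda$ and $g_n=\phi_n1_{\{W_n\le L\}}$, so that $0\le g_n\le1$. Apply Lemma 4 to each track in (5) and integrate over $\Omega$. This gives
$$\sum_nb_ng_n\le CL\int_\Omega d\omega+\sum_n\|r_n\|=:C_3.$$

If $x\in E_n'$, then $W_n\le L$ on $xB_1$. The symmetry of $\kappa$ and (10) therefore give
$$\langle f,b_ng_n\rangle=\int_{E_n}\kappa\big(1_{\{W_n\le L\}}\,b_n^*f\big)\,d\mu\ge c\alpha\,\kappa(B_1)\,\mu(E'_n).$$
Summing over $n$ yields $c\alpha s\le C_3\|f\|_1$, as required.

### The inequality for Γ

We use the induction argument of [GN, §6]. Normalize Haar measure so that $\Gamma$ has covolume $1$. The induced space $Y$ consists of the classes $[x,g]$ under the relation $[x\gamma,g]=[x,\gamma g]$, and $G$ acts on the right.

Choose a neighbourhood $O\subset B_1$ of the identity whose left $\Gamma$-translates are disjoint. Then $X\times O$ embeds in $Y$. Put $F([x,u])=f(x)$ for $u\in O$, and $F=0$ elsewhere.

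Choose an integer $n_1$ with $B_1G_nB_1\subset G_{n+n_1}$ for all $n$. For $u\in O$, integrating over the disjoint sets $u^{-1}\gamma O$ gives
$$\int_{G_{n+n_1}}F([x,ug])\,dg\ge\operatorname{vol}(O)\sum_{\gamma\in\Gamma\cap G_n}f(x\gamma).$$
By (F1), $\lambda_nf(x)\le C\beta_{n+n_1}F([x,u])$. Hence
$$\operatorname{vol}(O)\,\mu(\lambda_nf>\alpha)\le\mu_Y(\beta_{n+n_1}F>\alpha/C).$$
So (1) for $Y$ implies (1) for $X$.

### Convergence

Write $f=f_1+f_2$, with $f_1$ bounded and $\|f_2\|_1<\varepsilon/(C+1)$, where $C$ is the constant in (1). For $f_2$ and $\alpha=\varepsilon$, the right side of (1) is less than $1$, so the series in (1) converges. For $f_1$, (2) follows from (F2). Together these give (2) for $f$ with $3\varepsilon$ in place of $\varepsilon$. Almost everywhere convergence follows by Borel–Cantelli. ∎

## 6. Proof of Theorem C

The use of time delays goes back to Ornstein [O] and Tao [T], and Bowen and Burton [BB] created delays with cusps. Their surgery on surfaces is unavailable in higher dimension, so we use cyclic covers of one fixed manifold. We work with heat flow, which also lets us treat non-simple $G$.

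By the classification of Kazhdan and Kostant, $G$ has a quotient $G_1$ that is the identity component of the isometry group of a real or complex hyperbolic space $\mathbb H$. Rescale the metric on $G/K$ so that the maximal sectional curvature of $\mathbb H$ is $-1$. This only reparametrizes the balls. The volume entropy of $\mathbb H$ is $h=n-1$ for $\mathbb H^n_{\mathbb R}$ and $h=2n$ for $\mathbb H^n_{\mathbb C}$. In both cases we may take $n\ge2$.

### 6.1. A cyclic cover

**Lemma 5.** *There are a noncompact finite-volume manifold $M=\Gamma_0\backslash\mathbb H$ and a surjection $\varphi:\Gamma_0\to\mathbb Z$ that vanishes on some cusp group and is represented by a smooth closed square-integrable $1$-form.*

*Proof.* In real dimension $2$ or $3$, choose an orientable cusped $M$ containing a closed, connected, orientable, nonseparating hypersurface. In dimension $2$, take a punctured torus. In dimension $3$, every cusped hyperbolic manifold has a finite cover containing such a surface [CLR, Thm. 1.1]. The dual class has a compactly supported representative, so it has the required properties.

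In the remaining cases $h\ge3$. Let $\mathbf G$ be the $\mathbb Q$-group $\mathrm{SO}(n,1)$ of the standard quadratic form, or $\mathrm{SU}(n,1)$ of the standard Hermitian form over $\mathbb Q(i)$. Its arithmetic subgroups are nonuniform lattices. Some of them have infinite abelianization, by Millson [Mi] (see also [Lu]) in the real case and Shimura [Sh, Thm. 8.1] in the complex case. Thus
$$\mathcal V=\varinjlim\operatorname{Hom}(\Gamma',\mathbb Q)\ne0,$$
where $\Gamma'$ runs over the arithmetic subgroups of $\mathbf G(\mathbb Q)$. The group $\mathbf G(\mathbb Q)$ acts on $\mathcal V$ by conjugation.

Let $\mathbf N$ be the unipotent radical of the standard minimal rational parabolic subgroup $\mathbf P$, and put $N=\mathbf N(\mathbb R)$. By Malcev's theorem, a homomorphism from a lattice in $N$ to $\mathbb R$ extends uniquely to a continuous homomorphism on $N$. So restriction defines a $\mathbf P(\mathbb Q)$-equivariant map
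$$\operatorname{res}:\mathcal V\to\operatorname{Hom}(N,\mathbb R).$$

Suppose this map were injective. Then $\mathbf N(\mathbb Q)$ would act trivially on $\mathcal V$, and so would its rational conjugates. These generate a group containing the image of $\mathrm{SL}_2(\mathbb Q)$ under $\mathrm{SL}_2\to\mathrm{SO}(2,1)\subset\mathbf G$. But the image of $\operatorname{diag}(2,1/2)$ lies in $\mathbf P(\mathbb Q)$ and expands $\operatorname{Lie}N$. It therefore fixes no nonzero element of $\operatorname{Hom}(N,\mathbb R)$. This would force $\mathcal V=0$, a contradiction.

Choose $\varphi\ne0$ in the kernel of $\operatorname{res}$. Define it on a neat arithmetic subgroup $\Gamma_0$ of the identity component, and scale it to have image $\mathbb Z$. It vanishes on the cusp group $\Gamma_0\cap N$.

Every cusp group of $\Gamma_0$ is a lattice in a conjugate of $N$. On each cusp, represent $\varphi$ by the differential of its extension to that conjugate. By cutting off exact forms, these representatives extend to a closed form on $M$ representing $\varphi$.

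The extensions vanish on commutators, so at depth $s$ in a cusp the form has norm $O(e^s)$. The cross-section has volume $O(e^{-hs})$. Since $h>2$, the form is square-integrable. ∎

Let $\tilde M=\ker\varphi\backslash\mathbb H$. Integrating the form gives a function $\Phi$ on $\tilde M$ with $\Phi\circ S=\Phi+1$, where $S$ generates the deck group, and $\int_M|\nabla\Phi|^2<\infty$.

Let $p_t(x,y)$ be the kernel of $e^{t\Delta}$ on $\tilde M$. Fix a point $o\in\tilde M$ and a small ball $V$ about it that embeds in $M$.

**Lemma 6.** *For each compact $E\subset\tilde M$ there is $c>0$ such that*
$$p_t(x,S^jy)\ge ct^{-1/2}\qquad\big(x,y\in E,\ \ t\ge c^{-1}(1+j^2)\big).$$

*Proof.* The Ricci curvature is bounded below. So the Li–Yau Harnack inequality [LY] gives $u(t,x)\le C_ru(t+1,y)$ for positive solutions of the heat equation, whenever $t\ge1$ and $d(x,y)\le r$. Put $\theta(t)=p_t(o,o)$, a decreasing function of $t$.

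*On the diagonal.* For an integer $R\ge1$, let $\psi=(1-|\Phi|/R)_+$. Summing over deck translates gives
$$\|\psi\|_2^2\ge cR,\qquad\|\psi\|_1\le CR,\qquad\|\nabla\psi\|_2^2\le C/R.$$
Take $t\ge1$ and $R=\lceil C'\sqrt t\,\rceil$, with $C'$ large. By the spectral theorem,
$$\|e^{t\Delta/2}\psi\|_2^2\ge\|\psi\|_2^2-t\|\nabla\psi\|_2^2\ge cR.$$

Let $\psi'$ be the restriction of $\psi$ to the preimage of a compact set $M'\subset M$. Then $\|\psi-\psi'\|_2^2\le3R\operatorname{vol}(M\setminus M')$. So for a fixed large $M'$ we still have $\|e^{t\Delta/2}\psi'\|_2^2\ge cR$.

For $x,y$ above $M'$, Harnack's inequality and deck invariance give
$$p_t(x,y)\le\sqrt{p_t(x,x)p_t(y,y)}\le C\theta(t+2)\le C\theta(t).$$
Hence $cR\le\langle e^{t\Delta}\psi',\psi'\rangle\le CR^2\theta(t)$. Thus $\theta(t)\ge ct^{-1/2}$.

*Off the diagonal.* We use the standard resistance estimate. Let $u=p_t(o,\cdot)$ with $t\ge2$, and let $u_j$ be its mean on $S^jV$. The spectral theorem gives $\|\nabla u\|_2^2\le\theta(t)/t$.

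Apply Poincaré's inequality on the translates of a bounded connected smooth domain containing $V\cup SV$. These translates have bounded overlap, so
$$\sum_j|u_{j+1}-u_j|^2\le C\theta(t)/t,\qquad\text{and hence}\qquad|u_j-u_0|\le C\sqrt{|j|\theta(t)/t}.$$
By Harnack's inequality, $u_0\ge c\theta(t-1)\ge c\theta(t)$. Hence $u_j\ge c\theta(t)$ whenever $|j|\le c't\theta(t)$, and in particular whenever $|j|\le c''\sqrt t$. Two more applications of Harnack's inequality give $p_{t+2}(x,S^jy)\ge cu_j$. ∎

### 6.2. Delayed sources

By Lemma 5, some cusp of $M$ lifts isometrically to a cusp $\mathcal C\subset\tilde M$ with compact boundary. Its depth function $s$ satisfies $|\nabla s|=1$ and $\Delta s=-h$. For $a\ge1$, let $f_a$ be the uniform probability density on $\{ha\le s\le ha+1\}\subset\mathcal C$.

**Lemma 7.** *There are $c,C_4>0$ such that*
$$e^{t\Delta}f_a\ge c(t-a)^{-1/2}\ \text{ on }S^jV\qquad\text{whenever }t-a\ge C_4(\sqrt a+j^2).$$

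*Proof.* Run Brownian motion $\xi_t$, with generator $\Delta$, from the density $f_a$. Until the exit time $\zeta$ from $\mathcal C$, its depth is a one-dimensional Brownian motion with variance $2t$ and drift $-h$.

From initial depth $s_0$, the exit time has mean $s_0/h$ and variance $2s_0/h^3$. By Chebyshev's inequality, $|\zeta-a|\le C\sqrt a$ with probability at least $1/2$. On that event $t-\zeta$ is between $\frac12(t-a)$ and $\frac32(t-a)$, provided $C_4$ is large.

The strong Markov property gives
$$e^{t\Delta}f_a(y)\ge\mathbb E\big[1_{\{\zeta<t\}}\,p_{t-\zeta}(\xi_\zeta,y)\big].$$
Now apply Lemma 6 with $E=\partial\mathcal C\cup\overline V$. ∎

**Proposition 8.** *For every $m\ge1$ there are a finite connected cover $M_m$ of $M$ and a bounded $F_m\ge0$ on $M_m$ with the following properties. For normalized volume, $\|F_m\|_1\le C$, and*
$$\sup_{t\ge1}e^{t\Delta}F_m\ge cm\quad\text{on a set of measure at least }c.$$
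*The constants do not depend on $m$.*

*Proof.* Let $q=2^{2m}$. For $0\le j<q$ with binary expansion $j=\sum_{k<2m}j_k2^k$, put
$$a_j=1+b\sum_{k<2m}j_k4^k,$$
where $b$ is a large constant. Then $\sqrt{a_j}\le\sqrt b\,4^m$. Define
$$F=\sum_{j<q}f_{a_j}\circ S^{-j}.$$

Fix $i<q$, and a position $k\in[m,2m)$ with $i_k=1$. There are $2^k$ integers $j$ that have $j_k=0$ and the same digits as $i$ above position $k$. For each of them,
$$|i-j|<2^{k+1},\qquad\tfrac23b4^k\le a_i-a_j\le\tfrac43b4^k.$$
Choose $b$ so that $\frac23b\ge C_4(\sqrt b+4)$. Then Lemma 7 applies to each such $j$ at time $a_i$. Together these $j$ contribute at least $c\,2^k(b4^k)^{-1/2}=c'$ to $e^{a_i\Delta}F$ on $S^iV$.

Different positions $k$ involve disjoint sets of $j$. Therefore
$$e^{a_i\Delta}F\ge c'\,\#\{k\in[m,2m):i_k=1\}\qquad\text{on }S^iV.$$
For at least half of the $i<q$, the right side is at least $c'm/2$.

Let $M_m=\tilde M/\langle S^q\rangle$, and let $F_m$ be the sum of $F$ over the fibres. This summation commutes with heat flow. We have $\int F_m=q$ and $\operatorname{vol}M_m=q\operatorname{vol}M$. The sets $S^iV$, $0\le i<q$, embed disjointly in $M_m$. Normalizing the volume gives the claim. ∎

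### 6.3. From heat flow to balls and lattices

In the next two lemmas the balls are Riemannian. Let $\nu_t$ be the heat kernel of $\mathbb H$, viewed as a bi-invariant probability measure on $G_1$ with respect to its maximal compact subgroup.

**Lemma 9.** *In any $G_1$-action, viewed as a $G$-action, $\sup_{t\ge1}\nu_tF\le C\sup_{t\ge1}\beta_tF$ for all $F\ge0$.*

*Proof.* Let $\sigma_r$ be the sphere measure of radius $r$ on $G_1$, and put
$$w_k=\frac1{2k+1}\int_{k^2}^{(k+1)^2}\sigma_r\,dr.$$
By the heat kernel bounds of [DM] and [ADY, Thm. 5.9], for $t\ge1$ the radial distribution of $\nu_t$ has density at most
$$Ct^{-1/2}(1+r/t)^{C}e^{-(r-ht)^2/4t}\le C't^{-1/2}e^{-(r-ht)^2/8t}.$$
Since $|r-ht|\ge\sqrt{ht}\,|\sqrt r-\sqrt{ht}|$, it follows that $\nu_t\le\sum_kc_{t,k}w_k$ with $\sum_kc_{t,k}\le C$.

On any fixed ball, $\nu_t$ has uniformly bounded density for $t\ge1$. That part of $\nu_t$ is dominated by a multiple of the projection of one fixed $\beta_T$. So it suffices to show that $w_kF\le C\sup_t\beta_tF$ for large $k$.

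If $G$ is simple, then $w_k$ is an average of the measures $\int_{j-1}^j\sigma_r\,dr$, and each of these is at most $C\beta_j$.

Otherwise $G/K$ is the product of $\mathbb H$ and a symmetric space of rank $l-1$ and entropy $\delta'>0$, where $\delta^2=h^2+\delta'^2$. Put $u=\sqrt{t^2-r^2}$. By the volume estimate in Lemma 3, the projection of $\beta_t$ to $G_1$ has radial density comparable to
$$t^{-(l-1)/2}\,u^{(l-2)/2}\,e^{hr+\delta'u-\delta t}\qquad(r,u\ge1).$$
The exponent attains its maximum $0$ at $r=ht/\delta$, and its second derivative is $O(1/t)$ nearby. With $t=\delta k^2/h$, the density is therefore at least $c/k$ on $[k^2,(k+1)^2]$. Hence $w_kF\le C\beta_tF$. ∎

**Lemma 10.** *There are $R,c>0$, depending only on $G$ and $\Gamma$, with the following property. For any $G$-action and bounded $F\ge0$, the function $\tilde F(x)=\int_{B_R}F(xg)\,dg$ satisfies*
$$\mu\Big(\sup_{t\ge1}\lambda_t\tilde F>c\alpha\Big)\ge c\,\mu\Big(\sup_{t\ge1}\beta_tF>\alpha\Big).$$

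*Proof.* Give $\Gamma$ covolume $1$. Choose $R$ so that $Y=B_R\Gamma/\Gamma$ has measure at least $9/10$. Suppose $\beta_tF(x)>\alpha$, and put
$$I_0=\int_{B_t}F(xg)\,dg,\qquad I(y)=\int_{B_t}F(xg)1_Y(g^{-1}y)\,dg\quad(y\in G/\Gamma).$$
Then $0\le I\le I_0$, and the mean of $I$ is at least $9I_0/10$. So $I\ge I_0/2$ outside a set of measure at most $1/5$. Hence $I(u\Gamma)\ge I_0/2$ for a set of $u\in B_R$ of volume at least $7/10$.

If $g\in B_t$, $u\in B_R$ and $g^{-1}u\Gamma\in Y$, then $g\in u\gamma B_R$ for some $\gamma\in\Gamma\cap B_{t+2R}$. Thus
$$I(u\Gamma)\le\sum_{\gamma\in\Gamma\cap B_{t+2R}}\tilde F(xu\gamma).$$
By (F1), $\lambda_{t+2R}\tilde F(xu)>c\alpha$ for a set of $u\in B_R$ of volume at least $7/10$. Integrate over $x$, and use Fubini's theorem and the invariance of $\mu$. ∎

### 6.4. Completion of the proof

We finish with a product construction, as in [T] and [BB]. Write $M_m=\Gamma_m\backslash\mathbb H$ and $X_m=\Gamma_m\backslash G_1$. On functions lifted from $M_m$ to $X_m$, the operator $\nu_t$ is $e^{t\Delta}$. Set
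$$X=\prod_{k\ge1}X_{k^3},\qquad f(x)=\sum_kk^{-2}F_{k^3}(x_k),\qquad\tilde f(x)=\sum_kk^{-2}\tilde F_{k^3}(x_k).$$
Both functions are integrable.

By the Howe–Moore theorem, each $X_m$ is mixing for $G_1$, and hence so is $X$. The image of the lattice $\Gamma$ in the noncompact group $G_1$ is unbounded. Therefore $X$ is ergodic for both $G$ and $\Gamma$.

By Proposition 8 and Lemma 9, the events $\{\sup_t\beta_tF_{k^3}(x_k)>ck^3\}$ have probability bounded below. They are independent, so almost every $x$ lies in infinitely many of them. Hence $\sup_t\beta_tf=\infty$ almost everywhere. By Lemma 10, the same argument gives $\sup_t\lambda_t\tilde f=\infty$ almost everywhere.

Over any bounded range of $t\ge1$, both suprema are finite almost everywhere. So both limits superior are infinite.

Finally, suppose $G$ is simple. It then has rank one, so any norm balls satisfy $B_{at-C}\subset G_t\subset B_{at+C}$ for some $a>0$. By Lemma 3 and (F1), their averages dominate a constant multiple of the Riemannian averages of radius $at-C$. This proves Theorem C, and with it Theorem A. ∎
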